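# Reconstruction of words from their subwords of length $n^{2/5+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-deck of a word is the multiset of its scattered subwords of length $k$. We prove that every word of length $n$ is determined by its $k$-deck for $k=n^{2/5+o(1)}$. The best previous bound was $O(\sqrt n)$, obtained by Krasikov and Roditty in 1997. Equality of decks is lifted to a tower of homology covers, in which most factors of the two words are forced to have a second copy, and the positions of these copies are tested modulo a random prime. As a consequence, the nontrivial positive laws of the free nilpotent group of class $k$ have length at least $k^{5/2-o(1)}$.

## 1. Introduction

We are concerned here with a question of Kalashnik [9]: what is the least $k=k(n)$ such that every word of length $n$ is determined by its $k$-deck? For instance, $abba$ and $baab$ have the same $2$-deck, so that $k(4)>2$.

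A linear upper bound was given in [12]. It was reduced to $O(\sqrt{n\log n})$ by Scott [15], and to $O(\sqrt n)$ by Krasikov and Roditty [10], with the help of an inequality of Borwein, Erdélyi and Kós [4]. The constant was improved in [8]. In the other direction, Dudík and Schulman [6] proved that $k(n)\ge \exp(c\sqrt{\log n})$. These are still the best known orders of magnitude, although better bounds exist for restricted classes of words [1].

The square root bounds use only the power sums of the positions of a letter. By the pigeonhole principle, such information cannot lead below $\sqrt{n/\log n}$. We shall prove (Theorem 7.1) that
$$k(n)\le n^{2/5+o(1)} .$$
Thus $\sqrt n$ is not the true order of $k(n)$. We do not determine this order.

The two words will be read as paths in a tower of coverings
$$\Gamma_0\longleftarrow\Gamma_1\longleftarrow\cdots\longleftarrow\Gamma_{i+1},\qquad X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\cdots$$
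where $\Gamma_0$ records the position modulo two primes, and $X_0$ is a part of $\Gamma_{i+1}$ with some of its cycles filled in. The table below lists the main objects.

| Term | Meaning | Section |
|---|---|---|
| ring | cycle traced by a periodic word | 4.1 |
| phrase | letter, or long periodic factor | 4.2 |
| arc | sequence of consecutive phrases | 4.2 |
| twins | arcs with the same image in $X_j$ | 5.2 |
| stretch | long arc whose phrase lengths are quasi-polynomial | 7.3 |

We first show that words with the same deck have the same endpoint throughout the tower. This extends Scott's use of positions modulo a prime to nonlinear statistics. The mechanism is close to the modulus amplification of circuit complexity [3].

Next, we study how paths can meet in these covers. Iterated homology covers make the union of a few paths behave as in a tree, an idea which appears in the proof of the Ribes–Zalesskiĭ theorem by Auinger and Steinberg [2]. Together with a girth argument, it shows that most factors of our words have a twin.

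Twins occur at positions which are congruent modulo a random prime. This is unlikely for aperiodic factors, whose occurrences are far apart, as in the work of Robson [13] and Chase [5] on separating words. The remaining factors have a polynomial structure, by an argument in the spirit of Ruzsa's on congruence preserving functions [14]. The contradiction is found at the places where this structure stops.

## 2. Background

### 2.1 Subwords, periods and cycles

Let $\binom xw$ be the number of occurrences of $w$ as a scattered subword of $x=x_1\cdots x_n$. In the free associative algebra, one has the Magnus expansion
$$(1+x_1)\cdots(1+x_n)=\sum_w\binom xw\,w. \tag{1}$$
We write $x\equiv_k y$ if $\binom xw=\binom yw$ for all $|w|\le k$. For words of the same length $n\ge k$, this is equivalent to the equality of the $k$-decks. The relation is preserved by letter-to-letter maps, so it suffices to treat the alphabet $\{a,b\}$.

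Three classical facts will be used freely.

* A word of length at least $d+d'$ with periods $d$ and $d'$ has period $\gcd(d,d')$ [7].
* If an integer sequence satisfies a linear recurrence of order $e$ with extreme coefficients $\pm1$, and vanishes (or vanishes modulo some integer) at $e$ consecutive indices, then it does so everywhere.
* A multigraph with $V$ vertices and at least $2V$ edges has a cycle of length at most $2\log_2V+2$.

### 2.2 Homology covers

A *labelled graph* has directed edges labelled by $a$ or $b$, with at most one incoming and one outgoing edge of each label at each vertex. The *flow* of a path is the $1$-chain which it defines. All chains have coefficients in $\mathbb F_3$.

Let $X$ be a connected labelled graph with a base point, possibly with $2$-cells attached along some cycles. We identify a cell with its boundary. The *homology cover* of $X$ is the covering with group $H_1(X;\mathbb F_3)$. Two paths with the same origin have the same endpoint in it if and only if their flows in $X$ differ by a combination of cells.

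Given primes $p,q$, let $\Gamma_0$ have vertex set $\mathbb Z/pq$, with two edges $a,b$ from $t$ to $t+1$. Let $\Gamma_{i+1}$ be the homology cover of $\Gamma_i$. These are Cayley graphs of finite quotients of the free group on $a,b$, whose own Cayley graph will be called *the tree*.

### 2.3 Parameters

We fix $0<\delta<1/30$, take $n$ large, and set
$$\varepsilon=\frac\delta{10},\quad \Omega=n^{\varepsilon},\quad \Lambda=n^{\varepsilon^2/10},\quad P=n^{2/5+\delta},\quad L=\lceil\sqrt P\rceil,\quad N_0=\frac n{PL}.$$
Then
$$n^{1/3}\le N_0\le P/\Omega^{25}. \tag{2}$$
We also set $s=\lceil10\log n\rceil$, $r=\lceil\log_2s\rceil$ and $D=\lceil1/\varepsilon\rceil$. Implied constants may depend on $\delta$, and $\alpha\lesssim\beta$ means $\alpha\le\beta(\log n)^{O(1)}$.

The primes $p\in[P,2P]$ and $q\in[\Omega^3,2\Omega^3]$ are independent and uniformly distributed. A given nonzero integer of size $n^{O(1)}$ is therefore divisible by $p$ with probability $\lesssim1/P$.

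## 3. Lifting decks to covers

Let $\rho$ be a prime, and let $\phi$ be a morphism from a free monoid to an elementary abelian $\rho$-group $V$. We denote by $x^\phi$ the word whose $t$-th letter is the pair $(\phi(x_1\cdots x_{t-1}),x_t)$.

**Lemma 3.1.** *If $x,y$ have length $n$ and $x\equiv_Ky$ with $K\ge\rho k\log^3n$, then $x^\phi\equiv_ky^\phi$.*

*Proof –* Replace $V$ by a quotient which still separates the values of $\phi$ on the prefixes of $x$ and $y$. We may thus assume that its rank is $O(\log n)$.

Fix a word $w$ of length at most $k$ over the new alphabet. Let each letter $c$ act on the free $\mathbb Z$-module with basis $V\times\{0,\dots,|w|\}$ by
$$(v,h)M_c=(v+\phi(c),h)+\mathbf 1_{w_{h+1}=(v,c)}\,(v+\phi(c),h+1).$$
Then $\binom{x^\phi}w$ is the sum of the coefficients of the $(v,|w|)$ in $(0,0)M_{x_1}\cdots M_{x_n}$.

Write $M_c-1=T_c+R_c$, where $T_c$ lies in the augmentation ideal of $\mathbb Z[V]$ and $R_c$ increases $h$. A product of $e=\rho\operatorname{rank}V$ elements of this ideal is divisible by $\rho$, and a product containing $k+1$ factors $R_c$ is zero. Hence any product of more than $K$ factors $M_c-1$ is divisible by
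$$\rho^{\lfloor (K-k)/e\rfloor-k-1}>n^k .$$
By (1), the two subword counts are congruent modulo this number. Both lie in $[0,n^k]$, so they are equal. ∎

**Proposition 3.2.** *Consider a tower of $O(\log\log n)$ homology covers over $\Gamma_0$. Before each step, one may attach cells and restrict to a connected subcomplex containing the paths of $x$ and $y$. If $x,y$ have length $n$ and $x\equiv_Ky$ with $K\ge n^{2/5+2\delta}$, then they have the same endpoint in every member of the tower.*

*Proof –* Regard a path as a word over the alphabet of edges. Apply Lemma 3.1 with $\rho=p$, with $\rho=q$, and then with $\rho=3$ for each cover. The order of the equivalence is divided in all by $pq(\log n)^{O(\log\log n)}\le K$. At each stage, the two paths have thus the same multiset of edges, hence the same endpoint. ∎

## 4. Runs and rings

### 4.1 Lines

A *line* is a bi-infinite directed path in the tree whose label is periodic, with least period $\pi\le L$. Two distinct lines share fewer than $2L$ edges.

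**Lemma 4.1.** *For $i\ge1$, the image in $\Gamma_i$ of a line of period $\pi$ is a simple cycle of length $\pi o$, where $p\mid o$ and $o\mid3^ipq$.*

*Proof –* Suppose that two vertices of the line, at distance $m$, have the same image. Then $p\mid m$, and the path between them has zero flow in $\Gamma_0$. Let $u,u'$ be the words of length $\pi$ read from these vertices, and encode a word by the polynomial in $\mathbb F_3[z]$ which marks the positions of $b$. The path is encoded by $(u(z)-z^mu'(z))/(1-z^\pi)$. Hence $u(z)\equiv u'(z)$ modulo $z^p-1$. As $\pi<p$, we get $u=u'$, so that $\pi\mid m$. The number $o$ is the order of $u$ in the group of $\Gamma_i$. ∎

These cycles will be called *rings*.

Let $T_1,\dots,T_m$ be distinct lines, or directed paths of length less than $p$, in the tree. Suppose that consecutive ones meet, in fewer than $2L$ edges, and that the others are disjoint. Suppose also that on each line, of period $\pi$, the intersections with its two neighbours remain disjoint modulo $p\pi$. Rolling each line into a cycle of length $p\pi$ then turns the union into a labelled graph $Y$.

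**Lemma 4.2.** *If $m\le2^{i-1}$, two vertices of $T_1\cup\dots\cup T_m$ with the same image in $\Gamma_i$ have the same image in $Y$.*

*Proof –* For $m=1$, this is clear for a path, and follows from Lemma 4.1 for a line. Otherwise, split the sequence into two halves, with a common vertex $g$. By induction, the image of each half in $\Gamma_{i-1}$ has a label preserving map to $Y$.

Let $g_1,g_2$ be vertices of the two halves with the same image in $\Gamma_i$. The paths from $g$ to $g_1$ and to $g_2$ have the same flow in $\Gamma_{i-1}$. The support of this flow lies in the images of both halves, and contains a path between its ends. The label of this path, read in $Y$ from $g$, leads both to $g_1$ and to $g_2$. ∎

**Lemma 4.3.** *For $i\ge3$, if two distinct lines meet, the intersection of their rings in $\Gamma_i$ is the image of their intersection. In particular, two distinct rings meet in at most one path, of fewer than $2L$ edges.*

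*Proof –* Join a common vertex of the lines to a common vertex of the rings, along each of the lines. The two paths have the same flow in $\Gamma_{i-1}$. By Lemma 4.2, the part common to the two rings of $\Gamma_{i-1}$ is contained in the translates of the intersection by multiples of $p\pi$, and these are disjoint. The flow is therefore that of a path inside the intersection itself. This determines its endpoint in $\Gamma_i$. ∎

The next statement plays the role of Greendlinger's lemma in small cancellation theory [11].

**Lemma 4.4.** *Let $r+2\le i=O(\log\log n)$. Every nonempty set of at most $2n$ rings of $\Gamma_i$ contains a ring of which at least half of the edges lie on no other ring of the set.*

*Proof –* Suppose not, and let $\Sigma$ be the sum of the lengths of the rings. At each edge, form as many disjoint pairs of rings through it as possible. This gives at least $\Sigma/6$ pairs.

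Say that two pairs conflict if they involve a common ring, of period $\pi$, on which their edges are within $100L$ of each other modulo $p\pi$. A pair conflicts with $O(3^iqL)$ others, and each ring has length at least $p$. We can therefore choose twice as many pairs as there are rings, without conflict. Regarded as edges between rings, they contain a cycle of length at most $s$.

Lift this cycle to a sequence of lines. It satisfies the hypotheses of Lemma 4.2. Its initial and final contact points have the same image in $\Gamma_i$, but not in $Y$, a contradiction. ∎

### 4.2 Phrases and arcs

A *run* of a word is a maximal factor of least period at most $L$, provided that its length is at least $10L$. Cut the word at every point which is not interior to a run, and at the right end of every run. The resulting factors are the *phrases*. Whether a point is a cut depends only on the letters within distance $O(L)$ of it.

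A phrase is either a letter lying in no run, or a suffix of a run, of length more than $8L$. In the latter case it is said to be *long*. We attach to it the following data.

* Its *weight* is $1$ for a letter, and $L$ for a long phrase.
* The *type* of a letter is this letter. The type of a long phrase is the pair $(u,u')$ of the primitive periods read along its line from its two ends.
* The *opposite* of a long phrase of type $(u,u')$ and length $\ell$ has type $(u',u)$ and length $-\ell$. The opposite of a letter is its formal inverse, of length $-1$.

A phrase is *degenerate* if its length is within $100L$ of a positive multiple of $p$.

An *arc* is a sequence of consecutive phrases. When it is read in $\Gamma_i$, its *trace* is the union of the edges of its letters and of the entire rings of its long phrases.

**Definition 4.5.** An arc is *simple at level $i\ge3$* if it is a single phrase, or if it has no degenerate phrase and its nonconsecutive phrases have disjoint traces in $\Gamma_i$.

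This does not depend on the starting vertex, and persists at higher levels. By Lemmas 4.2 and 4.3, the trace of a simple arc is a string of edges and rings, in which consecutive members share a vertex or a path of fewer than $2L$ edges, their *junction*.

On an inner ring, the two junctions are joined by two directed paths. The *front* goes from the first junction to the second, and has more than $6L$ edges. The *back* goes from the second to the first, and has more than $90L$ edges.

Removing the complete turns from each long phrase leaves a simple directed path, the *spine*. A phrase which is shortened keeps a length at least $100L$. Hence, away from its ends, the label of the spine factors into phrases in the same way as the arc.

**Lemma 4.6.** *Let $A$ be simple at level $i$, and let $C$ be a ring which is not one of the rings of $A$.*

(i) *In $\Gamma_i$, a subpath of $C$ contained in the trace of $A$ has fewer than $14L$ edges.*

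(ii) *In $\Gamma_{i+1}$, the trace of $A$ contains $O(L)$ edges of $C$.*

*Proof –* (i) By Lemma 4.3, the subpath contains no front and no back. It consists thus of at most two parts of rings, each shorter than $2L$, and of consecutive letter phrases. These letters form a periodic factor lying in no run, so there are fewer than $10L$ of them.

(ii) Suppose first that the projection of $C$ to $\Gamma_i$ is not a ring of $A$. Join two common vertices along $C$, and inside the trace. The two flows in $\Gamma_i$ are equal. By (i), the vertices are within $14L$ of each other on $C$.

Otherwise, $C$ and a ring of $A$ are two disjoint lifts of the same ring. Then $C$ can only meet the two neighbours of that ring, and Lemma 4.3 applies. ∎

## 5. Twins

### 5.1 Filling the rings

Fix $i$ with $r+2\le i=O(\log\log n)$, and one or two words of length at most $n$, read from the base point of $\Gamma_{i+1}$. Let $X_0$ be the union of their traces, with a cell attached along the ring of each long phrase. Let $X_{j+1}$ be the union of their traces, with the corresponding cells, in the homology cover of $X_j$.

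Each $X_j$ has at most $2n$ cells. By induction, the union of the traces in $\Gamma_{i+1+j}$ maps onto $X_j$, preserving labels.

An *object* of $X_j$ is a cell, or the trace of an arc (of any word) which is simple at level $i$ and is read in $X_j$ with its long phrases along cells. An object, with its cells, has trivial first homology. It projects therefore isomorphically to the lower complexes. Since distinct lifts of a cell are disjoint, Lemma 4.4 and both parts of Lemma 4.6 hold for the cells and objects of $X_j$.

**Lemma 5.1.** *In $X_j$, every $1$-cycle contained in the union of at most $\min(2^j,s)$ objects is a combination of the cells of these objects.*

*Proof –* This is clear for $j=0$. In $X_{j+1}$, it suffices to treat a closed path passing once through each object, since a path which returns to an object can be split into two closed paths. Divide it into two halves, and let $U,U'$ be the projections to $X_j$ of the corresponding unions of objects.

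The projected flow is a combination of cells. Only cells of the objects can occur in it. Otherwise, Lemma 4.4 applied to the other cells would give one with half of its edges in $U\cup U'$, whereas Lemma 4.6 allows only $O(sL)$ such edges.

After correction by cells of $U$ and of $U'$ respectively, the two halves define the same chain. Thus $U\cap U'$ contains a path joining their ends. By induction, $U$ and $U'$ have trivial first homology, so they lift isomorphically. The lift of this path divides our closed path into two cycles, each of which is a combination of cells of the objects. ∎

### 5.2 Existence of twins

Two arcs read in $X_j$ are *twins* if their phrases have the same traces and the same ends, in the same or in the reverse order. Up to taking opposites in the second case, corresponding phrases have the same type, and their lengths are congruent modulo the length of their ring. This length depends only on the type, and is a multiple of $pq$. If the words are read from the same vertex, the positions of corresponding cuts are congruent modulo $pq$.

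From now on, $j\ge r$.

**Lemma 5.2.** *There is an absolute integer constant $C_0\ge20$ with the following property. If two phrases of a simple arc $A$ meet an object $A'$, then the part of $A$ between them, deprived of a weight at most $C_0L$ at each end, is empty or has a twin in $A'$.*

*Proof –* The intersection $I$ of the two traces is connected. Indeed, by Lemma 5.1, two paths with the same ends, one in each trace, become equal chains after correction by cells of the respective objects.

Thus $I$ contains each intermediate letter of $A$, and the front or the back of each intermediate ring. If it contains the back, then this ring is a cell of $A'$ by Lemma 4.6(i), and it lies entirely in $I$. If two consecutive backs are both missing, the connection must pass through the junction. Hence $I$ contains the spine $\gamma$ of the intermediate part of $A$, apart from its extreme phrases.

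Now $\gamma$ is a simple directed path in the trace of $A'$. A part of $\gamma$ which stays on one ring accounts for a weight $O(L)$ in $A$. Discard at most two such parts at each end. What remains crosses consecutive phrases of $A'$, all in increasing or all in decreasing order, since turning back would make it revisit a junction.

In the first case, $\gamma$ follows the spine of $A'$. Cuts are determined locally by the label, so the phrases agree up to a margin $O(L)$. In the second case, $\gamma$ contains no letter phrase of $A'$ and follows the backs. Its runs then lie on the rings of $A'$ and end at the last vertices of the junctions, which are the cuts of $A'$. ∎

**Proposition 5.3.** *Consider $N=O(n)$ simple arcs in $X_j$. Suppose that a combination of their flows, with nonzero coefficients, is a combination of cells. An arc reduced to one phrase may contribute any chain supported on its trace. Then, in any family of disjoint subarcs of weight at least $C_0L$, all but $O(sN)$ have a twin in another of the arcs.*

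*Proof –* Take as objects the arcs and the *extra* cells, that is, the cells of the combination which belong to none of the arcs. Every edge of an extra cell lies on another object. Each subarc of the family also meets another object. For, the edge of an inner letter must be cancelled, and the front and the back of an inner ring have different coefficients, so that its own cell cannot cancel both.

Mark eight evenly spaced vertices on each extra cell. Along each arc, take every $(5s+1)$-th subarc without a twin, and mark in it a vertex lying on another object. Regard each mark as an edge from its object to that other object.

If the conclusion fails, there are at least eight times as many marks as objects. Colour the objects black and white so that a quarter of the marks go from black to white. These marks contain a cycle of length at most $s$. It gives a closed path which, by Lemma 5.1, is a combination of cells of the objects of the cycle.

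Let $O$ be a black object of this cycle. After correction by cells of $O$, the part of the path in $O$ is supported on the other objects. Hence $O$ contains a path between two of its marks which is covered by fewer than $s$ other objects. If $O$ is an extra cell, this path has at least $p/9$ edges, contrary to Lemma 4.6. If $O$ is an arc, the path crosses $5s$ subarcs without twins. Five of them meet the same object, and Lemma 5.2 gives a twin of the third one. ∎

### 5.3 Cutting a word into simple arcs

**Proposition 5.4.** *There is a level $i=O(\log\log n)$, $i\ge r+2$, with the following property. Any $e$ disjoint arcs of total weight $ML$, in a word of length at most $n$, can be cut into $N$ arcs simple at level $i$, where*
$$\mathbf E N\lesssim e+\min(M/L,\,N_0).$$

*Proof –* At most $\min(M,2n/P)$ phrases have length at least $P/2$, and each of them is degenerate with probability $\lesssim L/P\lesssim1/L$. We make the degenerate phrases into separate arcs.

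Independently of $p$, divide the given arcs into *slices* of weight between $C_0L$ and $(C_0+1)L$, up to a remainder in each arc. By Lemma 4.2, there is $i_0=O(\log\log n)$, $i_0\ge r+2$, such that an arc without degenerate phrase which meets at most $2\log^3n$ slices is simple at level $i_0$. Set $i=i_0+r+2$, and form the complexes $X_j$ over $\Gamma_{i_0+1}$.

Consider a minimal arc without degenerate phrase which is not simple at level $i$. It contains $m\ge\log^3n$ slices, and its extreme phrases meet in $\Gamma_i$. We get a closed path in $X_{r+1}$, whose flow in $X_r$ is a combination of cells. It is made of $O(m/\log^3n)$ arcs simple at level $i_0$. By Proposition 5.3, at least half of the $m$ slices have a twin inside the arc.

On the other hand, the sequence of types of a given slice, or of its opposite, occurs only $O(m)$ times within a distance of $O(m)$ slices. Indeed, there are $O(m)$ long phrases in this range, and two occurrences of a slice made of letters are more than $L$ apart, since it contains no run. Each occurrence is a twin with probability $\lesssim1/P$.

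The expected number of slices with such a twin is thus $\lesssim Mm/P$. Summing over dyadic ranges of $m$, the expected maximal number of disjoint nonsimple arcs is $\lesssim M/P\le\min(M/L,N_0)$. It remains to cut greedily. ∎

## 6. Smooth arcs

Let $(\ell_j)$ be the sequence of the lengths of the phrases of an arc, and let $\sigma$ be the shift. Let $d$ be a period of the sequence of types. Its *weight* is that of $d$ consecutive phrases. We say that $d$ is a *period modulo $q$* if $(\sigma^d-1)\ell\equiv0\pmod q$, and a *quasi-period* if $(\sigma^d-1)^D\ell=0$.

In the latter case, $\ell_j$ is a polynomial of degree less than $D$ on each class modulo $d$. The types, the lengths and the positions of the cuts then extend to all $j\in\mathbb Z$. We call this the *extension* of the arc. Its lengths need not be positive. Clearly, $qd$ is a period of the extension modulo $q$.

Set $B=100DC_0$. For $w\ge L$, divide a word into *blocks* of consecutive phrases, of weight in $[w,2w)$, except for the last one, which may be lighter.

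**Definition 6.1.** A *window* of scale $w$ is the union of $B$ consecutive full blocks. It is *smooth* if it has a quasi-period of weight less than $w$.

No window of scale $L$ is smooth, for it would be a periodic word made of letter phrases.

**Example 6.2.** Apart from its beginning, the word $ab^3a^5b^7\cdots$ has quasi-period $2$. If it is long enough, one of its phrases has exactly the length of the rings of $a$ and $b$. The arcs on the two sides of this phrase are then twins in reverse order. Thus, smooth windows may have twins for every $p$.

**Lemma 6.3.** (i) *Let two arcs have quasi-periods of weight less than $w$. If they share a subarc of weight at least $(B-1)w$, their extensions coincide. If they contain twins of this weight, the equalities of types and the congruences between twins hold all along the extensions.*

(ii) *Let $d$ be the least quasi-period of an extension. For all but $O(\log n)$ primes $q$, we have $q\nmid d$, and every period modulo $q$ is a multiple of $d$.*

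(iii) *A window of scale $w$ which is not smooth has a period modulo $q$ of weight less than $w$ for only $O(\log n)$ primes $q$.*

*Proof –* (i) The types agree everywhere by the theorem of Fine and Wilf. The difference of the sequences of lengths is annihilated by $(\sigma^d-1)^D(\sigma^{d'}-1)^D$, where $d,d'$ are the quasi-periods. This recurrence relates only phrases of the same type, and its order has weight less than $2Dw$.

(ii) Let $G_j$ be the polynomial which gives the lengths on the class of $j$ modulo $d$. Its coefficients are rationals of height $n^{O(1)}$, whose denominators divide $D!\,d^D$. For each prime $\rho\mid d$ such that $d/\rho$ is a period of the types, choose a nonzero difference $G_{j+d/\rho}-G_j$. Exclude the primes $q$ which divide $d$ or one of these differences.

Let $d'$ be a period modulo $q$. Then $G_{j+d'}(X+d')\equiv G_j(X)$ modulo $q$. Iterating $q$ times, we get $G_{j+qd'}\equiv G_j$, hence $G_{j+\gcd(d,d')}\equiv G_j$ for all $j$. By the choice of $q$, this forces $d\mid d'$.

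(iii) Suppose that the window has such periods $d_1,\dots,d_D$ modulo $D$ distinct primes. The terms of $\prod_h(\sigma^{d_h}-1)\ell$ are divisible by the product of these primes and bounded by $2^Dn$, so they vanish. Extend the window by this recurrence. We get a sequence with a least quasi-period $d\le n^D$, and with polynomials $G_j$ of height $n^{O(1)}$, to which the proof of (ii) applies. A period modulo $q$ of the window, of weight less than $w$, persists in this extension. Unless $q$ is one of the excluded primes, it is a multiple of $d$, and the window would be smooth. ∎

## 7. Reconstruction

**Theorem 7.1.** *For every $\delta>0$ and all sufficiently large $n$, a word of length $n$ is determined by its $k$-deck whenever $n^{2/5+2\delta}\le k\le n$.*

The proof occupies Sections 7.1 to 7.5. We may assume that $\delta<1/30$. Suppose that two distinct binary words of length $n$ have the same $k$-deck. Take the level $i$ of Proposition 5.4, and form the complexes $X_j$ of these words for $j\le j_0=r+\lceil10/\varepsilon^2\rceil+2$.

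### 7.1 A minimal pair

Let $x,y$ be any distinct words of the same length $m\le n$. Denote by $\eta_j(x,y)$ the probability that they can be read in $X_j$ from a common vertex to a common vertex, with their runs along cells. By Proposition 3.2, $\eta_{j_0}=1$ for the original pair.

Choose $(x,y,j)$ so as to minimize $m\Lambda^{-j}\eta^{-1/\varepsilon}$, where $\eta=\eta_j(x,y)$. The minimum is at most $n\Lambda^{-j_0}$. Hence $\eta\ge1/\Omega$ and $j>r$. Moreover, any pair of distinct words of length $m'\le n$ satisfies
$$\eta_{j-1}(x',y')\le\eta\,(\Lambda m'/m)^\varepsilon. \tag{3}$$

Whenever $x,y$ have such a reading in $X_j$, fix one and project it to $X=X_{j-1}$. There, the two flows differ by a combination of cells. We say that $x$ and $y$ *meet* at the position $t$ if their prefixes of length $t$ end at the same vertex of $X$.

**Lemma 7.2.** *There are an event $\mathcal E$ of probability at least $\eta/2$, and $O(\Lambda)$ disjoint open intervals, called gaps, with the following properties. On $\mathcal E$, the readings exist and follow the same edges outside the gaps. For each position $t$ in a gap,*
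$$\Pr(\mathcal E\text{ holds, and }x,y\text{ do not meet at }t)\ge\eta/(2\Lambda^2). \tag{4}$$

*Proof –* Let $C$ be a constant with $C^{-\varepsilon}<1/2$. Start from the event that the readings exist. As long as there is a position at which the conditional probability of not meeting is positive but less than $\Lambda^{-2}$, restrict to the event that the words meet there.

The words differ between any two of the chosen positions, since meeting propagates along equal factors. After $\lceil C\Lambda\rceil+1$ steps, the event would still have probability at least $\eta/2$, and two chosen positions would be within $m/(C\Lambda)$ of each other. This contradicts (3), so the process stops earlier, with an event $\mathcal E$.

Consider the intervals between consecutive positions at which the words always meet on $\mathcal E$. The gaps are those on which $x$ and $y$ differ. By (3), each of them is longer than $m/(C\Lambda)$. ∎

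A phrase of $x$ or $y$ is *active* if it lies in a gap, together with its ends. An arc is active if all its phrases are. Let $ML$ be the total active weight.

On $\mathcal E$, the difference of the flows of $x$ and $y$ is carried by the active phrases, and by parts of $O(\Lambda)$ other phrases. By Proposition 5.4, we are in the situation of Proposition 5.3, with $N$ arcs, where
$$\mathbf EN\lesssim\Lambda+\min(M/L,N_0). \tag{5}$$

Call a twin *displaced* if it is active, and if two corresponding cuts have different positions. Any given arc is a displaced twin of a given window with probability $\lesssim1/P$.

**Lemma 7.3.** *Let $\mathcal W$ be a fixed family of active windows of the same scale. If each of them has a displaced twin on $\mathcal E$ with probability $\lesssim\Omega^{-3}$, then $|\mathcal W|\lesssim\Omega^2\,\mathbf EN$.*

*Proof –* An active twin in another arc, if it is not displaced, lies in the other word, and makes $x$ and $y$ meet at the beginning of the window. By (4), for each window, the probability that $\mathcal E$ holds and that it has no twin in another arc is at least $\Omega^{-2}$.

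Only $O(N)$ windows are not contained in one arc, and $\mathcal W$ is the union of $B$ families of disjoint windows. By Proposition 5.3, the number of windows without a twin is $\lesssim N$ on $\mathcal E$. Take expectations. ∎

### 7.2 Choice of a scale

Let $\nu(w)$ be the number of active windows of scale $w$ which are not smooth.

**Lemma 7.4.** (i) *If $w\ge\Omega^4L$ and $\nu(w/\Omega^4)\le P/\Omega^3$, then $\nu(w)\lesssim\Omega^2N_0$.*

(ii) *We have $\nu(L)>P/\Omega^3$.*

*Proof –* (i) Let $W$ be counted by $\nu(w)$. Except with probability $\lesssim\Omega^{-3}$, it has no period modulo $q$ of weight less than $w$. Fix such a $q$. A twin of $W$ has the same types and the same lengths modulo $q$ as $W$ or its opposite. In each orientation, the arcs with this property are at a weight at least $w$ from each other.

None of them lies in a union of consecutive smooth windows of scale $w/\Omega^4$. Indeed, by Lemma 6.3(i), such a union has a period modulo $q$ of weight less than $qw/\Omega^4<w$. Each active one therefore meets a window counted by $\nu(w/\Omega^4)$, or is within a weight $O(w)$ of the end of a gap. There remain $O(P/\Omega^3+\Lambda)$ candidates, and Lemma 7.3 applies.

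(ii) Suppose that $\nu(L)\le P/\Omega^3$. As no window of scale $L$ is smooth, $M=O(\nu(L)+\Lambda)$. The sequence of types of such a window has $O(M)$ active occurrences. Lemma 7.3 and (5) give $M\lesssim\Omega^2(\Lambda+M/L)$, whence $M\lesssim\Omega^2\Lambda$.

Let $F\in\mathbb F_3[z]$ be the difference of the polynomials which mark the positions of $b$ in $x$ and $y$. It is nonzero. On a ring, each letter of the period occurs equally often at all positions modulo $p$. Hence, on $\mathcal E$,
$$(1-z)F\equiv0\pmod{z^p-1}.$$
Multiply the left-hand side by $1-z^\pi$ for each of the $O(M+\Lambda)$ long phrases which meet a gap, $\pi$ being its period. We obtain a fixed nonzero polynomial with $O((M+\Lambda)^2L)\lesssim\Omega^5L$ terms. On $\mathcal E$, its lowest exponent is congruent to another one modulo $p$. This has probability $\lesssim\Omega^5L/P$, whereas $\Pr(\mathcal E)\ge1/(2\Omega)$. ∎

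Let $v$ be the largest scale of the form $\Omega^{4h}L$ such that $\nu(v)>P/\Omega^3$, and set $w=\Omega^8v$. By (2) and Lemma 7.4,
$$\nu(v)>\Omega^{22}N_0,\qquad\nu(w)\lesssim\Omega^2N_0. \tag{6}$$

### 7.3 Stretches

A block of scale $w$ is *regular* if it belongs to $B$ windows, all smooth. A *stretch* is a maximal sequence of regular blocks. By Lemma 6.3(i), it has an extension, which agrees with the word on the stretch and on $B-1$ further blocks on each side.

A *section* is a maximal active subarc of a stretch. Stretches without a section will be ignored. By (6), the number of sections is $\lesssim\Omega^2N_0$, and so is the number of irregular blocks containing an active phrase.

A stretch, and each of its sections, is *coarse* if its least quasi-period has weight at least $v$. Only $\lesssim\Omega^{10}N_0$ of the windows counted by $\nu(v)$ meet an irregular block, and the others lie in coarse sections. Therefore,
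$$\text{the total weight of the coarse sections is at least }\tfrac12\Omega^{14}N_0w. \tag{7}$$

Let $S$ be coarse, with least quasi-period $d$. We say that $q$ is *good* for $S$ if the conclusion of Lemma 6.3(ii) holds. This fails with probability $\lesssim\Omega^{-3}$.

Suppose that $q$ is good, and that the extension of a stretch $S'$, with least quasi-period $d'$, can be aligned with that of $S$ or its opposite, so that the types and the lengths modulo $q$ agree. Then $d\mid qd'$, so that $d\mid d'$. Thus $S'$ is coarse, and $d'/d\le\Omega^8$. Two such alignments with the same orientation differ by a multiple of $d$.

We say that $S$ is *linear* if its lengths form an arithmetic progression on each class modulo $d$.

**Lemma 7.5.** *The sections of the coarse stretches which are not linear have total weight $\lesssim\Omega^2N_0w$.*

*Proof –* It suffices to check the hypothesis of Lemma 7.3 for a window $W$ in such a section, of a stretch $S$. Fix a good $q$. The candidates for a twin of $W$ are at a weight at least $v$ from each other in each orientation. Hence $\lesssim\Omega^{10}N_0$ of them meet an irregular block.

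For a phrase of $W$, let $f(\lambda)$ and $\tau(\lambda)$ be the polynomials giving the length and the initial position of the phrase situated $d\lambda$ places further. Choose the phrase so that $\deg f\ge2$. A candidate in a stretch $S'$ gives in the same way polynomials $f',\tau'$, by interpolation at the multiples of $d'/d$. If it is a twin, then $(f,\tau)\equiv(f',\tau')$ modulo $p$, by Lemma 6.3(i).

The candidates in $S'$ fall into $O(\Omega^8)$ classes, according to their orientation and their index modulo $d'$. Within a class, the pairs $(f',\tau')$ differ by translations of $\lambda$. Suppose that they are not rational translates of $(f,\tau)$. Then only $O(1)$ primes $p$ can give a twin in this class. Indeed, apart from $O(1)$ primes, the two leading coefficients of $f$ determine the translation as the reduction of a fixed rational number, and $p$ must then divide a fixed nonzero rational of height $n^{O(1)}$. These classes contribute a probability $\lesssim\Omega^{10}N_0/P$.

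For each remaining candidate, $(f',\tau')(\lambda)=(f,\tau)(\lambda+\xi)$ with $\xi$ rational. Its distinguished phrase has length $|f(\xi)|$, and an end at the position $\tau(\xi)$. Those for which $\xi$ is within $2\Omega^8$ of a critical point of $\tau$ number $O(\Omega^8)$ in each class, hence $\lesssim\Omega^{18}N_0$ in all.

Among the others, if $\xi$ and $\xi'$ lie in the same unit interval, then $\tau(\xi')$ lies between $\tau(\xi-d'/d)$ and $\tau(\xi+d'/d)$. The second candidate, if it is in the same word as the first, is thus within one quasi-period of it. Each unit interval therefore accounts for $O(\Omega^8)$ candidates. Now the sum of the $|f(\xi)|$ is at most $4n$, while $f$ has degree at least $2$ and leading coefficient at least $1/D!$ in absolute value. Hence only $O(n^{1/3})$ unit intervals occur.

By (2), the probability of a displaced twin is $\lesssim\Omega^{-3}+\Omega^{18}N_0/P\lesssim\Omega^{-3}$. ∎

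### 7.4 Cancellation along the stretches

A *site* is a phrase of the extension of a stretch, together with an orientation. It is *active* if it is an active phrase of the stretch itself. The shift $\sigma$ moves a site in the direction of its orientation. The *sign* of a positively oriented site is $+1$ in $x$ and $-1$ in $y$, and opposite sites have opposite signs.

Assume that $\mathcal E$ holds. Whenever two arcs of weight at least $Bw$, contained in sections, are twins, identify their corresponding sites, together with all their shifts and opposites. This generates an equivalence relation $\sim$. By Lemma 6.3(i), equivalent sites have the same type and congruent lengths, and their positions are congruent modulo $pq$. The relation has the following property.

$(*)$ *If $\theta\sim\theta'$, and if $\theta$ and $\sigma^h\theta'$ are active, with $h\ge0$, then $\theta,\sigma\theta,\dots,\sigma^h\theta$ can be read in $X$, with the long phrases along cells, beginning as $\theta$ and ending as $\sigma^h\theta'$.*

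To see this, take a chain of identifications from $\theta$ to $\theta'$. Each stretch in the chain provides a reading on an interval of shifts, and consecutive readings agree at a common shift. A vertex and a type determine the next phrase in either direction, since the lengths are congruent. The readings therefore fit together on the union of the intervals, which contains $0$ and $h$.

In particular, equivalent active sites have the same flow modulo cells. For a class $\theta$, let $c(\theta)\in\mathbb F_3$ be the sum of the signs of its active sites.

**Lemma 7.6.** *On $\mathcal E$, the classes with $c\ne0$ have total weight $\lesssim(N+\Omega^2N_0)w$.*

*Proof –* Cut the $N$ arcs further at the ends of the sections and of the irregular blocks. We get $N'\lesssim N+\Omega^2N_0$ arcs. Mark the classes containing an extreme phrase of one of them.

The unmarked classes which contain an active site form $O(N')$ intervals for $\sigma$. An arc which enters such an interval runs through all of it, so that $c$ is constant on it. Opposite intervals have opposite values of $c$.

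For each pair of opposite intervals with $c\ne0$, choose one subarc representing it, with the corresponding coefficient. Add one phrase for each pair of opposite marked classes, and the arcs lying outside the sections. Modulo cells, the total flow is unchanged, so Proposition 5.3 applies to these $O(N')$ arcs.

A subarc of weight at least $Bw$ of a representative has no twin in another of these arcs. Indeed, the other representatives belong to different classes, and the remaining arcs have weight less than $2w$. The representatives have thus total weight $\lesssim N'w$. ∎

### 7.5 The ends of the stretches

Set $Z=\Omega^5N_0w$. Let $H$ be the least integer $H\ge w$ such that at least $Z/H$ sections of coarse linear stretches have weight at least $\Omega^2H$. Put $H=\infty$ if there is none.

Decompose the weights dyadically. The minimality of $H$, the bound on the number of sections and Lemma 7.5 give
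$$\sum_{\text{coarse sections}}\min(\text{weight},H)\lesssim\Omega^2Z. \tag{8}$$
Comparing with (7), we see that $H$ is finite.

For each stretch, let $h$ be the least period of its types whose weight is at least $H$. This weight is less than $2H$, and equivalent sites have the same $h$. A site $\theta$ is a *boundary site* if exactly one of $\theta$ and $\sigma^h\theta$ is active. By (8), the boundary sites of the coarse stretches have total weight $\lesssim\Omega^2Z$.

Consider each coarse linear stretch with a section of weight at least $\Omega^2H$. Orient it so that the number of letters in a quasi-period is nondecreasing. In each class modulo $h$, call the last active site *terminal*. Terminal sites are boundary sites, and do not depend on $p,q$. Since a stretch has $O(\Lambda)$ sections,
$$Z/\Lambda\lesssim\text{the total weight of the terminal sites}. \tag{9}$$

**Lemma 7.7.** *Let $\theta$ be a terminal site. With probability at least $\Omega^{-2}$, the event $\mathcal E$ holds, $\theta$ is the only terminal site of its class, and $c(\theta)\ne c(\sigma^h\theta)$.*

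*Proof –* The other cases being symmetric, suppose that $\theta$ is positively oriented, in a stretch $S$ of $x$. Say that $\theta'$ is *synchronous* with $\theta$ if $\sigma^e\theta$ and $\sigma^e\theta'$ have the same type and the same initial position for all $e\in\mathbb Z$.

Given a good $q$, the number of boundary sites which can be equivalent to $\theta$ is $\lesssim\Omega^2Z/v+\Omega^2N_0\lesssim\Omega^{15}N_0$. For each of them which is not synchronous, equivalence requires $p$ to divide a fixed nonzero integer of size $n^{O(1)}$. Hence, except with probability $\lesssim\Omega^{-3}$, all the boundary sites equivalent to $\theta$ are synchronous with it.

A synchronous boundary site is positively oriented. Indeed, by the choice of the orientation of $S$, the sum of the lengths over a quasi-period remains positive from $S$ onwards. Apart from $\theta$, there are thus at most three such sites $\theta'$, corresponding to the following cases:

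1. $\theta'$ is active in $y$;
2. $\sigma^h\theta'$ is active in $x$;
3. $\sigma^h\theta'$ is active in $y$.

The site $\theta$ contributes $+1$ to $c(\theta)-c(\sigma^h\theta)$, and so does an equivalent site of the third kind. As $1$ and $2$ are nonzero in $\mathbb F_3$, it suffices to exclude equivalent sites of the first two kinds. One of the first kind makes $x$ and $y$ meet at the beginning of $\theta$, and this is controlled by (4).

Suppose that there is a site $\theta'$ of the second kind. It belongs to a stretch $S'\ne S$ of $x$ with the same extension as $S$. By linearity, every length of the extension between $S$ and $S'$ lies between two actual lengths of the same class, and is in particular positive. This part of the extension therefore spells a word.

The phrases of this word are those of the extension. For, each long phrase lies in a periodic factor of length at least $10L$, whose ends are determined by the types. A run sharing $2L$ letters with a long phrase lies on its line, and any other run would also occur in $S$.

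Let $V$ be the word spelled by $\theta,\dots,\sigma^{h-1}\theta$, and let $U$ be the factor of $x$ between the same positions. Then $U\ne V$, since otherwise all the windows from $S$ to $S'$ would be smooth, and we would have $S=S'$.

The weight of $S$ is at least $\Omega^2H$, and the weight of $V$ is less than $2H$. By linearity again, each length in $V$ is at most a constant times the mean length of its class in $S$. Hence $|V|=O(m/\Omega^2)$.

If $\theta\sim\theta'$, then by $(*)$ the words $U$ and $V$ can be read in $X$ between the same vertices, with their runs along cells. They do not depend on $p,q$. By (3), this event has probability at most
$$\eta\,\bigl(O(\Lambda/\Omega^2)\bigr)^\varepsilon\le\eta/\Lambda^{10}.$$

The required probability is therefore at least
$$\frac{\eta}{2\Lambda^2}-\frac\eta{\Lambda^{10}}-\frac{(\log n)^{O(1)}}{\Omega^3}\ge\Omega^{-2}.\qquad∎$$

*Proof of Theorem 7.1 –* When the conclusion of Lemma 7.7 holds for $\theta$, one of the classes of $\theta$ and $\sigma^h\theta$ has $c\ne0$. These two classes have the same weight, and each class arises in this way at most twice. Taking expectations, we get from (9), Lemma 7.6 and (5)
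$$\frac{Z}{\Lambda\Omega^2}\lesssim\Omega^2N_0w .$$
Since $Z=\Omega^5N_0w$, this says that $\Omega\lesssim\Lambda$, which is false for large $n$. ∎

### 7.6 Positive laws

**Corollary 7.8.** *A nontrivial semigroup identity of the group of unitriangular integer matrices of size $k+1$ has length at least $k^{5/2-o(1)}$. The same holds for the free nilpotent group of class $k$ and countable rank.*

*Proof –* For $|w|\le k$, the number $\binom xw$ is an entry of the image of $x$ under the substitution $c\mapsto1+\sum_{w_h=c}E_{h,h+1}$. An identity $x=y$ therefore implies $x\equiv_ky$, and Theorem 7.1 applies. The second statement follows, since the matrix group is nilpotent of class $k$. ∎

**Remark 7.9.** The exponent $2/5$ comes from Proposition 5.4. Up to logarithmic factors, closed loops cost $n/(PL)$ cuts and degenerate phrases cost $nL/P^2$ cuts, while Section 7 requires fewer than $P$ cuts. The choice $L=\sqrt P$ then allows $n$ to be almost $P^{5/2}$. Whether $k(n)=n^{o(1)}$ remains open.
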